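# Partition Polytopes Have Small Shadows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Least-squares clusterings with prescribed cluster sizes correspond to the vertices of a partition polytope, and the sites that produce a clustering form its normal cone. We ask how many of these cones are visited when the sites move along a line, or depend linearly on any fixed number of parameters. A special case is the number of breakpoints of the parametric assignment problem or, up to a factor of two, the number of vertices of a planar shadow of the Birkhoff polytope. The known bounds for this number are $n^{\Omega(\log n)}$ and $2^{O(n)}$.

We prove the upper bound $2^{n^{o(1)}}$, which excludes every lower bound of the form $2^{n^c}$ with $c>0$. It holds for projections to any fixed dimension of all $0/1$ flow polytopes. The main ingredient is a theorem on networks with fixed costs: if the supplies change by a total of $B$, then after deleting $n^{o(1)}B$ arcs, the cost of every almost tight path is close to one of $2^{n^{o(1)}}$ numbers.

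## 1. Introduction

Assigning data points to sites so as to minimize the sum of squared distances, subject to prescribed cluster sizes, is a basic step in constrained clustering. It amounts to linear optimization over a partition polytope [1, 2]. Borgwardt and Happach [8] studied the normal cones of these polytopes and proposed their volume as a measure of how robust a clustering is to changes of the sites. With Zirkelbach [9], they used a linear motion of the sites to transform one clustering into another. The length of such a transition is governed by the number of normal cones that a line can meet.

This is an old question in parametric optimization. With $n$ clusters of size one and the unit vectors as data, the partition polytope is the Birkhoff polytope, and the question asks for the number of breakpoints of the assignment problem with costs $c+\lambda c'$.

For shortest paths the answer is $n^{\Theta(\log n)}$, by Gusfield [13] and Carstensen [10]; see also [17]. For minimum cost flows with exponentially large capacities it is exponential [10, 20]. Assignments lie between these two problems. Hrubeš and Yehudayoff [15] give the bounds $n^{\Omega(\log n)}$ and $2^{O(n)}$, pose the gap as an open problem, and relate it to the $\tau$-conjecture for Newton polygons [16]. See [18] for a survey and [7] for recent bounds for a special class of costs.

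### Contributions and Outline

Section 2 fixes notation, Section 3 states the results, Section 4 proves them, and Section 5 lists what remains open.

**Section 3.1.** We show that **shadows of $0/1$ flow polytopes with $m$ arcs have $2^{m^{o(1)}}$ vertices**. This covers the Birkhoff polytope and all bounded-shape partition polytopes.

**Section 3.2.** We reduce this to a statement about a single cost vector: **almost tight paths have few different costs**. The reduction proceeds in rounds that dispose of longer and longer cycles, as in [11]. It uses directed low-diameter decompositions in the manner of [4, 5].

**Section 3.3.** We prove that statement by **splitting a family of potentials into cells**, using pointwise minima and maxima. The induction is modelled on partitioning arguments in incidence geometry [14]. It also uses energy increments [12] and the comparison principle for monotone operators [3].

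## 2. Preliminaries

### 2.1 Clusterings and Partition Polytopes

Let $X\subset\mathbb R^d$ consist of $n$ points. A clustering $C=(C_1,\dots,C_k)$ of $X$ is **feasible** if $s_i^-\le |C_i|\le s_i^+$ for given bounds. Let $w(C)\in\mathbb R^{dk}$ list the sums $\sum_{x\in C_i}x$. The convex hull of these vectors over all feasible clusterings is the **bounded-shape partition polytope** $\mathcal P^\pm$.

If $s^-=s^+$, then $C$ is a least-squares assignment to the sites $a=(a_1,\dots,a_k)$ exactly when $a$ lies in the normal cone of $w(C)$; see [8].

### 2.2 Flows and Potentials

A **$0/1$ flow polytope** is the convex hull of the $0/1$ flows with prescribed supplies in a loopless directed multigraph. The **residual graph** of such a flow reverses the arcs that carry flow and keeps the others. Its vector of out-degrees minus in-degrees is the same for all these flows.

We regard each edge as a pair of opposite arcs with costs $c(vu)=-c(uv)$, and write $uv$ even if there are parallel edges. The node set is $V$ and the edge set is $E$. A **potential** is a vector $y\in\mathbb R^V$. The **slack** of an arc is
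$$r_y(uv)=c(uv)+y_u-y_v .$$
Costs and slacks of paths are sums over their arcs. Paths are simple and directed.

### 2.3 Defects and Almost Tight Paths

Fix $\zeta>0$ and put $\varphi(s)=\max(-1,\min(1,s/\zeta))$. Define
$$x_y(uv)=\varphi(r_y(uv)),\qquad \Delta y(u)=\sum_{uv\text{ leaving }u}x_y(uv).$$
Then $\Delta$ is continuous, it is unchanged when a constant is added to $y$, and $\sum_u\Delta y(u)=0$. The **defect** of $y$ with respect to $b\in\mathbb R^V$ is $\|\Delta y-b\|_1$.

For potentials $f,g$ let $A=\{u:f_u>g_u\}$ and
$$\Phi(f,g):=\sum_{u\in A,\,v\notin A}\bigl(x_f(uv)-x_g(uv)\bigr)=\sum_{u\in A}(\Delta f-\Delta g)(u).\tag{1}$$
Every term of the first sum is nonnegative, since $\varphi$ is monotone. We call it the **contribution** of its edge. The second sum gives $\Phi(f,g)\le\|\Delta f-\Delta g\|_1$.

Fix a finite set $\Theta$ of positive numbers. For $\theta\in\Theta$, a **$\theta$-path** of $y$ is a path of slack less than $\theta$ all of whose arcs have slack greater than $\zeta$. An arc $uv$ is a **descent** across $f$ if $y_u>f_u$ and $y_v\le f_v$.

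**Lemma 1.** *For potentials $y,f$ there is a set of at most $\Phi(y,f)$ arcs with the following property. On a $\theta$-path of $y$ that avoids it, $y-f$ drops by less than $\theta$ along each descent across $f$.*

*Proof.* Take the descents with $r_y>\zeta$ and $r_f\le0$. Each contributes at least $1$ to (1). On any other descent of a $\theta$-path, the drop is $r_y-r_f<\theta$. ∎

To **block** $f$ means to add these arcs to a set $F$ of forbidden arcs.

## 3. Main Results

### 3.1 Shadows and Moving Sites

**Overview.** We state the bound for flow polytopes and apply it to assignments and clusterings.

**Theorem 2.** *Fix $p\in\mathbb N$ and $\varepsilon>0$. For all sufficiently large $m$, every linear image in $\mathbb R^p$ of a $0/1$ flow polytope with at most $m$ arcs has at most $2^{m^\varepsilon}$ vertices.*

The linear map may have arbitrary real coefficients.

**Corollary 3.** *Fix $p$.*

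1. *Linear images in $\mathbb R^p$ of the $n\times n$ Birkhoff polytope have at most $2^{n^{o(1)}}$ vertices. In particular, the parametric assignment problem has at most $2^{n^{o(1)}}$ breakpoints.*
2. *A $p$-dimensional affine space of site vectors meets the interiors of at most $2^{(nk)^{o(1)}}$ normal cones of $\mathcal P^\pm$.*

There is also a consequence for the convex assignment problems studied in [6].

**Corollary 4.** *Fix $p$. A convex function, given by a comparison oracle, of $p$ rational linear objectives can be maximized over all $n\times n$ assignments in time $2^{n^{o(1)}}$ times a polynomial in the binary input length.*

### 3.2 Costs of Almost Tight Paths

**Overview.** Changing the supplies of a network changes its residual graph, and hence its distances. We show that nearly all of this variation is confined to paths through a small set of arcs.

**Theorem 5.** *Fix $\varepsilon>0$ and let $N\ge|V|+|E|+|\Theta|$ be sufficiently large. Let $\mathcal Y$ be a family of at most $2^N$ potentials, all of defect at most $B$ with respect to the same vector, where $B\ge1$. Then there is a list $L$ of at most $2^{N^\varepsilon}$ real numbers with the following property.*

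*For each $y\in\mathcal Y$ there is a set $F$ of at most $N^\varepsilon B$ arcs such that, for all $\theta\in\Theta$, every $\theta$-path of $y$ avoiding $F$ has cost within $N^3\theta$ of a member of $L$.*

The link to Theorem 2 is as follows. Once most path costs lie in a short list, we restrict the parameters so that short sums of these costs barely vary. The optimal flows then come, up to a small defect, from potentials for one fixed cost vector. Theorem 5 produces a list for much longer paths, and we repeat.

### 3.3 Splitting a Family of Potentials

**Overview.** Theorem 5 is proved by induction on the set $U$ of nodes that the paths may use. One step shrinks $U$ by a factor $M_i$ and increases the total defect by a factor of at most $M_i^\varepsilon$. Three different values $M_i$ are needed.

Fix $0<\varepsilon<1/100$, let $N\ge|V|+|E|+|\Theta|$ be sufficiently large, and put
$$M_3=N^\varepsilon,\qquad M_2=M_3^{\varepsilon/100},\qquad M_1=M_2^{\varepsilon/100}.$$
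For $U\subseteq V$, a **cell of type $i$** is a pair $(U',b')$ with $U'\subseteq U$, $|U'|\le|U|/M_i$ and $b'\in\mathbb R^V$.

**Theorem 6.** *Let $U\subseteq V$, and let $\mathcal Y$ be a finite family of potentials of defect at most $B$ with respect to $b$, where $B\ge N^{-\log N}$. There are a subfamily containing a fraction at least $2^{-N^{4\varepsilon}}$ of $\mathcal Y$, a list $L$ of at most $N^4$ numbers, and at most $N^2$ cells with the following property.*

*For each $y$ in the subfamily there are a set $F$ of at most $M_3B$ arcs and one potential $y'$ for each cell $(U',b')$ such that:*

1. *For each $i$, the defects $\|\Delta y'-b'\|_1$ of the cells of type $i$ sum to at most $M_i^\varepsilon B/8$.*
2. *Every $\theta$-path of $y$ inside $U$ that avoids $F$ splits into pieces of two kinds. At most $M_3$ pieces have cost within $6N\theta$ of $L$. Each other piece is a $\theta$-path of $y'$ inside $U'$ for some cell, and at most $M_i^\varepsilon/4$ of these pieces use cells of type $i$.*

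## 4. Proofs

We derive Theorem 2 from Theorem 5, then Theorem 5 from Theorem 6, and finally prove Theorem 6. Rounding of large parameters to integers is ignored.

### 4.1 Proofs for Section 3.1

The first lemma is a weak form of a lemma of Goemans; see [19].

**Lemma 7.** *Let $v\in\mathbb R^D$. The nonzero values $|x\cdot v|$ with $x\in\mathbb Z^D$ and $\|x\|_\infty\le D$ lie in $D^{O(1)}$ dyadic intervals.*

*Proof.* Among these vectors choose $x_1,\dots,x_D$ greedily, with $x_i$ minimizing $|x\cdot v|$ outside the span of its predecessors. Let $i$ be minimal such that $x$ is in the span of $x_1,\dots,x_i$. The greedy choice and Cramer's rule give $|x_i\cdot v|\le|x\cdot v|\le D^{2D+1}|x_i\cdot v|$. ∎

**Lemma 8.** *Let $H$ be a digraph on at most $4m$ nodes. Each arc has a nonnegative scale and a length $0$ or $1$, and at most $4S\le4m$ arcs have length $1$. Let $G\ge\log^2m$, with $m$ large. One can delete $O(S\log^2m/G)$ arcs of length $1$ so that the following holds.*

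*Every remaining simple cycle $C$ is, as an arc vector, a signed sum of at most $64m^2$ simple cycles of length at most $G$, whose scales do not exceed the largest scale on $C$.*

*Proof.* Discard the arcs one by one in order of decreasing scale. Before each step, delete arcs as follows until all strong components have diameter at most $G/3$.

Suppose that $u,v$ lie in one component and $\operatorname{dist}(u,v)>G/3$. For $i<G/7$, consider the unit arcs of the component whose tail is within distance $i$ from $u$, and those whose head is within distance $i$ to $v$. These sets are disjoint. By symmetry, assume that the first set, of size $n_i\ge1$, contains at most half of the unit arcs of the component for all such $i$.

Since $n_i\le4m$, some $i\ge1$ has $n_i-n_{i-1}=O(\log m/G)\,n_i$. Delete the at most $n_i-n_{i-1}$ arcs of the component that leave the ball of radius $i$, and charge them to these $n_i$ arcs. Afterwards, each charged arc lies in no component or in one with at most half as many unit arcs. So an arc is charged $O(\log m)$ times, which bounds the number of deletions.

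Let $C$ avoid the deleted arcs. Just before its first arc is discarded, it lies in a component of diameter at most $G/3$ whose scales are at most the largest scale on $C$. Fix a root there, with shortest paths $P_v$ from the root to $v$ and $Q_v$ back. Then
$$C=\sum_{uv\in C}\bigl[(P_u+uv+Q_v)-(P_v+Q_v)\bigr].$$
These are at most $8m$ closed walks. Each has length at most $G$ and decomposes into at most $8m$ simple cycles. ∎

**Proof of Theorem 2.** Assume $\varepsilon<1/5$. Remove the arcs whose flow is constant on the polytope, and then the isolated nodes. Now the components of every residual graph are strongly connected.

A small perturbation of the linear map does not decrease the number of vertices, so assume that distinct flows have distinct images. After dropping coordinates, the image is full-dimensional. Let $c^1,\dots,c^p$ be the coordinates of the map, and put $c_\lambda=\sum_i\lambda_ic^i$.

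*Scales.* For each vertex of the image, let $\lambda$ be a sum of $p$ independent inner facet normals at that vertex. Write each normal as a vector of minors of differences of projected flows. Then $c_\lambda$ has a unique minimizing flow. Let $D_\lambda$ be its residual graph, and let $Z$ be the set of these vectors $\lambda$.

Let $y^\lambda_v$ be the average $c_\lambda$-distance in $D_\lambda$ from the nodes of its component to $v$. All cycles have positive cost, so the resulting slacks $r_\lambda$ are positive on $D_\lambda$. Multiplied by the size of its component, a slack is a polynomial of degree $p$ in the numbers $c^i(e)$, with integer coefficients of size $m^{O(1)}$.

Let $\Theta$ consist of the powers of two within a factor $4m$ of some $r_\lambda(e)$. By Lemma 7, $|\Theta|=m^{O(1)}$. Hence Theorem 5 is available with $N=m^{O(1)}$ and with $m^\varepsilon$ in place of $N^\varepsilon$.

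*Invariant.* We shrink $Z$ in rounds. We maintain numbers $S$ and $A\ge1$, a list $\mathcal L$ of linear functions on $\mathbb R^p$, and for each $\lambda\in Z$ a set $F_\lambda$ of at most $S$ arcs of $D_\lambda$. Whenever $P$ is a single arc of $D_\lambda$ or a path in $D_\lambda-F_\lambda$, we require
$$\max_{\mu\in Z}|c_\mu(P)-\ell(\mu)|\le A\,r_\lambda(P)\quad\text{for some }\ell\in\mathcal L.\tag{2}$$
Initially $S=m$, $A=1$, each $F_\lambda$ contains all arcs, and $\mathcal L$ consists of $0$ and the arc costs. One round has three steps.

*Step 1: Restricting the parameters.* Put $G=m^{4\varepsilon}$ and $K=m^5A$. Let $\mathcal L^*$ be the set of signed sums of at most $2G+2$ members of $\mathcal L$. We choose $Z'\subseteq Z$ so that for all $\lambda,\mu\in Z'$:

- $|\ell(\mu)-\ell(\lambda)|\le\theta/K$ whenever $\ell\in\mathcal L^*$, $\theta\in\Theta$ and $|\ell(\lambda)|\le K\theta$;
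- $|g(\mu)-g(\lambda)|\le\max_Z|g|/K$ for every linear function $g$.

The first property holds on each face of the arrangement of hyperplanes $\ell=i\theta/K$, for integers $|i|\le K^2+1$. For the second, take a basis of $\operatorname{span}Z$ from $Z$ with maximal absolute determinant. All coordinates of points of $Z$ lie in $[-1,1]$, and we fix them up to $1/(pK)$. By pigeonholing,
$$|Z'|\ge|Z|\big/(|\mathcal L^*|\,mA)^{O(1)}.$$

*Step 2: Passing to a fixed cost vector.* For $\lambda\in Z'$, build a digraph $H$ with the following arcs.

- Each arc $e$ of $D_\lambda$ has scale $r_\lambda(e)$. Its length is $1$ if $e\in F_\lambda$ and $0$ otherwise.
- Each $e\in F_\lambda$ has a reversed copy of the same scale and length.
- Each $e\in F_\lambda$ has two new nodes, with arcs $\operatorname{tail}(e)\to e^-$ and $e^+\to\operatorname{head}(e)$ of scale $0$ and length $1$.
- For $e_1,e_2\in F_\lambda$, each path $Q$ in $D_\lambda-F_\lambda$ from $\operatorname{head}(e_1)$ to $\operatorname{tail}(e_2)$ gives an arc $e_2^-\to e_1^+$. It represents $Q$ reversed, and has scale $r_\lambda(Q)$ and length $0$.

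For $\mu\in Z'$, label each arc by the value of $\beta=c_\mu-c_\lambda$ on the arc or reversed path it represents. Arcs of scale $0$ have label $0$.

A simple cycle $C$ in $H$ of length at most $G$ and largest scale $s$ represents a signed sum of at most $2G+2\le m$ paths to which (2) applies. Their largest slack $s'$ is at most $ms$. Thus some $\ell\in\mathcal L^*$ approximates the cost of $C$ within $mAs'$ on $Z$, and $|\ell(\lambda)|\le2mAs'$. If $s'>0$, apply Step 1 with $s'<\theta\le2s'$ and with $g$ the approximation error. We obtain
$$|\beta(C)|\le(2+mA)s'/K\le3s/m^3 .$$
This also holds if $s'=0$.

Apply Lemma 8. Every remaining cycle has $|\beta(C)|$ at most half its largest scale. So the weights $\beta+\text{scale}/2$ have no negative cycle, and there are numbers $\pi_v$ such that
$$\beta(uv)+\tfrac12\operatorname{scale}(uv)+\pi_u-\pi_v\ge0\tag{3}$$
on all remaining arcs. Let $F_\lambda^0$ consist of those $e\in F_\lambda$ for which one of the four associated unit arcs was deleted. Then
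$$|F_\lambda^0|\le S_0:=Sm^{-3\varepsilon}.$$

Consider the potential $y=y^\lambda+\pi$ for the costs $c_\mu$. By (3), every arc of $D_\lambda-F_\lambda^0$ has $r_y\ge r_\lambda/2$. Applying (3) to the reversed arcs and paths gives
$$r_y(P)\le\tfrac32\,r_\lambda(P)\tag{4}$$
for each path $P$ in $D_\lambda-F^0_\lambda$ whose first and last arcs lie in $F_\lambda$.

If $S_0<1$, then $D_\lambda$ is optimal for every $\mu\in Z'$. Hence $|Z'|=1$ and we stop.

*Step 3: Extending the list.* Otherwise take a maximal-determinant basis of $\operatorname{span}Z'$ from $Z'$, and fix a member $\mu$ of it. For sufficiently small $\zeta$, the potentials from Step 2 have defect at most $4S_0$ with respect to the common degree vector of the residual graphs. There are at most $2^m$ of them, so Theorem 5 applies.

Let $F'_\lambda$ be the union of $F^0_\lambda$ and the resulting forbidden sets for the at most $p$ basis members. Then $|F'_\lambda|\le Sm^{-\varepsilon}$.

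A path $P$ in $D_\lambda-F'_\lambda$ consists of an initial and a final part avoiding $F_\lambda$, and a possibly empty middle part satisfying (4). At each basis member, the cost of the middle part is within $3N^3r_\lambda(P)$ of a listed number. Linear interpolation approximates it within $3pN^3r_\lambda(P)$ on all of $Z'$. Thus (2) holds for $Z'$ and $F'_\lambda$, with $A$ replaced by $A+3pN^3$ and with a list of size at most $2|\mathcal L|^2\,2^{pm^\varepsilon}$.

There are at most $1/\varepsilon$ rounds. Throughout, $A=m^{O(1)}$ and $\log|\mathcal L|=O(m^\varepsilon)$. So the original set $Z$ has size $2^{O(m^{5\varepsilon})}$. As $\varepsilon$ was arbitrary, the theorem follows. ∎

**Proof of Corollary 3.** The Birkhoff polytope is a $0/1$ flow polytope with $n^2$ arcs.

For $\mathcal P^\pm$, join each data point to each cluster. Give each point supply $1$, and give cluster $i$ demand $s_i^-$ and $s_i^+-s_i^-\le n$ parallel arcs to a sink. Then $\mathcal P^\pm$ is a linear image of a flow polytope with at most $2nk$ arcs. Project it orthogonally onto the linear span of the given affine space. Vertices whose open normal cones meet that space have distinct vertices as images. ∎

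**Proof of Corollary 4.** It suffices to enumerate the vertices of the image in $\mathbb R^p$. Maintain the convex hull of the vertices found so far. For each inequality describing it, solve an assignment problem in that direction, breaking ties lexicographically by the $p$ objectives. This finds a new vertex or certifies that none is missing. For fixed $p$, the work is polynomial in the input length and the number of vertices. ∎

### 4.2 Proofs for Section 3.2

**Proof of Theorem 5.** Start with $U=V$. Apply Theorem 6 repeatedly to partition the family into at most $(N+1)2^{N^{4\varepsilon}}$ subfamilies.

For each subfamily and cell, group the potentials $y'$ by their defect, rounded up to a positive multiple of $B/N^2$. For each $y$, the rounded defects of type $i$ sum to at most $M_i^\varepsilon B/4$. Recurse on each group with the node set $U'$. The depth is bounded in terms of $\varepsilon$, so all defect bounds remain above $N^{-\log N}$.

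Let $F$ be the union of the forbidden sets of $y$ and all its descendants. By induction on $|U|$, we have $|F|\le4M_3|U|^\varepsilon B$, because
$$M_3B+\sum_{i=1}^3 4M_3\Bigl(\frac{|U|}{M_i}\Bigr)^{\varepsilon}\frac{M_i^\varepsilon B}{4}\le4M_3|U|^\varepsilon B .$$
The same computation shows that a $\theta$-path avoiding $F$ splits into at most $4M_3N^\varepsilon$ pieces, each with cost within $6N\theta$ of one of the lists.

Together these lists have size $2^{O(N^{4\varepsilon})}$. Taking all sums of at most $4N^{2\varepsilon}$ members gives a list of size $2^{O(N^{6\varepsilon})}$ and an error below $N^3\theta$. Finally, rescale $\varepsilon$. ∎

### 4.3 Proofs for Section 3.3

Write $M=M_1$ and $\eta=M_2^{-4}$. The notation $\tilde O$ hides powers of $\log N$ that depend only on $\varepsilon$.

Draw a member of $\mathcal Y$ uniformly and add uniform noise from a tiny ball. The noise can be taken so small that all $\theta$-paths remain $\theta$-paths. It suffices to prove the conclusion on an event of probability $2^{-N^{4\varepsilon}}$, and then to keep one perturbed copy of each member that occurs in the event.

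Replace $b$ by $\Delta y^0$ for a fixed $y^0\in\mathcal Y$, and $B$ by $3B$. The estimates below leave room for this constant. From now on, all distributions are absolutely continuous and supported on potentials of defect at most $B$.

#### Arrangements

For a collection of potentials, let $\sigma(v)$ be the maximum of $|\Delta f-b|(v)$ over the collection. Let $\chi(e)$ be the total contribution of the edge $e$ to $\Phi(f,g)$ over all ordered pairs in the collection.

**Lemma 9.** *Let $f$ be built from a collection by pointwise minima and maxima. If a member $g$ has $g_u=f_u$, then $|x_f(uv)-x_g(uv)|\le\chi(uv)$. In particular, $f$ has defect at most $\sum_v\sigma(v)+2\sum_e\chi(e)$.*

*Proof.* Suppose $f_v<g_v$. Some member $g'$ has $g'_u\ge f_u$ and $g'_v\le f_v$, since otherwise monotonicity of the expression would give $f_v>f_v$. Then
$$x_g(uv)\le x_f(uv)\le x_{g'}(uv),$$
and the edge contributes $x_{g'}(uv)-x_g(uv)$ to $\Phi(g,g')$. The case $f_v>g_v$ is symmetric, and the case of equality is trivial. ∎

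An **arrangement** is a list of potentials $f^1,\dots,f^j$, called **references**, together with a type in $\{1,2,3\}$. The **pattern** of $v$ at $y$ is $\{i:y_v>f^i_v\}$. For $\emptyset\ne I\subsetneq[j]$, put $f^-=\max_{i\in I}f^i$ and $f^+=\min_{i\notin I}f^i$, and define
$$U_I=\{v\in U:f^-_v<f^+_v\},\qquad y^I=\min(\max(y,f^-),f^+),\qquad b^I=\Delta\min(f^-,f^+).$$
Nodes of $U$ with pattern $I$ lie in $U_I$, and $y^I=y$ on them.

In an arrangement of type $i$, the pattern $I$ is **light** if $|U_I|\le|U|/M_i$. All other patterns, including $\emptyset$ and $[j]$, are **heavy**. A node lies in fewer than $j$ sets $U_I$, so
$$\text{there are at most }(j+1)M_i\text{ heavy patterns.}\tag{5}$$
A node is **covered** at $y$ if its pattern is light. Our cells will be the pairs $(U_I,b^I)$ with $I$ light and $U_I\neq\emptyset$, and we will take $y'=y^I$. The **load** of the arrangement at $y$ is
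$$\sum_i\Phi(y,f^i)+\sum_I\|\Delta y^I-b^I\|_1.$$

**Lemma 10.** *Let $W=\{v:y_v>\min_if^i_v\}$, and define $\sigma,\chi$ for $y,f^1,\dots,f^j$. Then*
$$\sum_I\|\Delta y^I-b^I\|_1\le2j\sum_{v\in W}\sigma(v)+8j\sum_{e\text{ meets }W}\chi(e).$$
*If all these potentials have defect at most $B'$, the load is $O(j^3B')$.*

*Proof.* The potentials $y^I$ and $\min(f^-,f^+)$ agree outside
$$W_I=\{v:f^-_v<\min(y_v,f^+_v)\}\subseteq W.$$
At each node $v$, compare each of the two with a member of the collection that has the same value at $v$. Use the same member for both if $v\notin W_I$.

The values of $\Delta$ for these members differ by at most $2\sigma(v)$, and they agree outside $W_I$. By Lemma 9, each incident edge adds an error of at most $2\chi(e)$. The errors cancel if $e$ does not meet $W_I$. Each node lies in fewer than $j$ sets $W_I$, which gives the inequality. The last statement follows from (1). ∎

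Call a path **listed** if its cost is within $6N\theta$ of an arc cost, or of a difference $f_v-f_u$ of one of the fixed potentials $f$ chosen below. Adding a $y$-dependent constant to $f$ does not affect these differences.

**Lemma 11.** *After blocking $j$ references, each a shift of a fixed potential, a $\theta$-path avoiding $F$ splits into $O(j^2)$ pieces. Each piece is listed or has constant pattern.*

*Proof.* Walk along the path. On meeting a descent across $f^i$, jump to the last descent across $f^i$. By Lemma 1, $y-f^i$ lies in $(0,\theta)$ at both tails. So the skipped part is listed, as is the last descent itself.

There are at most $j$ jumps. Between jumps the pattern can only grow, so it changes on at most $j$ arcs. ∎

#### Covering Unpredictable Nodes

We use the standard energy increment in the following form.

**Lemma 12.** *Given finitely many random variables $q$ with values in $[-1,1]$ and numbers $\tau,\gamma>0$, there is a partition $\mathcal P$ with at most $2^{\tau/\gamma}$ parts and the following property. Every refinement $\mathcal P'$ that splits each part into at most $2^\tau$ pieces satisfies*
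$$\operatorname{avg}_q\ \mathbb E\bigl(\mathbb E[q\mid\mathcal P']-\mathbb E[q\mid\mathcal P]\bigr)^2\le\gamma.$$

*Proof.* Refine as long as the inequality fails. Each step increases $\operatorname{avg}_q\mathbb E\bigl(\mathbb E[q\mid\mathcal P]^2\bigr)\le1$ by more than $\gamma$. ∎

Let $\nu$ be a distribution, let $R\subseteq U$, and fix $M^{10}$ nodes called **anchors**. For $v\in R$ and an anchor $a$, define the quantile
$$q_{va}(y)=\nu\{y':y'_v-y'_a\le y_v-y_a\}.$$
Given a partition, let $\hat q_{va}$ be the mean of $q_{va}$ on each part. The node $v$ **deviates** at $y$ for $a$ if $|q_{va}(y)-\hat q_{va}(y)|>\eta$. It is **loose** in a part for $a$ if the mean of $|q_{va}-\hat q_{va}|$ on that part exceeds $\eta^2$.

**Lemma 13.** *There is a partition with at most $2^{M_3^2}$ parts, each equipped with*

- *an exceptional subset of $R$,*
- *$\tilde O(M^{10})$ arrangements of type 2 with $\tilde O(1)$ references each,*
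- *$M^{10}$ arrangements of type 3 with $\eta^{-5}$ references each, all of defect at most $B$.*

*The references of an arrangement depend on $y$ only through its part and a common additive constant. The expected size of the exceptional set is at most $M^{-22}|R|$.*

*With probability at least $1-M^{-22}$, each arrangement of type 2 has load $\tilde O(M^{33})B$, and every nonexceptional node of $R$ that is loose or deviates for some anchor is covered.*

*Proof.* Apply Lemma 12 to the $q_{va}$, with $\tau=(\eta^{-5}+1)M_3$ and $\gamma=\eta^8$. Fix a part, with conditional distribution $\nu'$, and an anchor $a$. Normalize all potentials to vanish at $a$. For $v\ne a$, a **level set** at $v$ is a set $\{y':y'_v>s\}$. Write $S_v(y)$ for the one with $s=y_v$.

*Type 3.* Draw $\eta^{-5}$ references from $\nu'$. We can choose them so that $S\setminus S'$ contains a reference whenever two level sets satisfy $\nu'(S\setminus S')\ge\eta^4$. To see this, shrink $S$ and enlarge $S'$ to level sets whose measures are multiples of $N^{-20}$, and take a union bound over the $N^{O(1)}$ pairs.

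The pattern of $v$ records which references lie in $S_v(y)$. Hence level sets with the same pattern differ in measure at most $2\eta^4$. Choose one level set $S_I$ for each heavy pattern that occurs. Declare $v$ exceptional if $\operatorname{Cov}_{\nu'}(q_{va},1_{S_I})\ge\eta^3/4$ for some $I$.

Refining by the sets $S_I$ raises the energy of each such $q_{va}$ on this part by at least $\eta^6/4$. By (5) and Lemma 12, the expected exceptional fraction, summed over the anchors, is at most $4M^{20}\eta^2$.

Suppose that $v$ is loose and $\nu'(S_v(y))\in[\eta,1-\eta]$. Put $q=q_{va}$, $q_0=q(y)$ and $S=S_v(y)$. Since $q\ge q_0$ on $S$ and $q\le q_0$ outside,
$$\operatorname{Cov}(q,1_S)=\mathbb E\bigl[(q-q_0)(1_S-\nu'(S))\bigr]\ge\eta\,\mathbb E|q-q_0|\ge\eta^3/2 .$$
So $v$ is covered or exceptional.

*Type 2.* Call $y$ **high** at $v$ if $\nu'(S_v(y))\le\eta$. Discard the potentials that are high at more than $\sqrt\eta\,|R|$ nodes of $R$. They have probability at most $\sqrt\eta$. Let $\nu''$ be $\nu'$ conditioned on the rest. Except with probability $N^{-9}$, all sets $S_v(y)$ have $\nu''$-measure at least $N^{-10}$.

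For each power of two $z$ with $4\le z\le N^{10}$, take $O(\log N)$ references, each the maximum of $z$ independent samples from $\nu''$. By the same rounding and union bound, we can choose them so that:

1. Level sets $S,S'$ with $\nu''$-measures in $(1/(2z),1/z]$ and the same pattern satisfy $\nu''(S\cap S')\ge\nu''(S)/2$. Otherwise each group of samples would hit $S$ and miss $S'$ with constant probability.
2. For each reference $f$ and node $v$, we have $\nu''\{y:y_v>f_v\}\le30\ln N/z$.

Fix a heavy pattern, and consider the level sets $S_v(y)$ with $y$ high at $v$ that have this pattern and measure in this range. Let $S$ be one of them. By the first property, at least half of $S$ is high at each node $v$ that occurs. So at most $2\sqrt\eta\,|R|$ nodes of $R$ occur, and we declare them exceptional. By (5), this adds a fraction $\tilde O(M_2\sqrt\eta)=\tilde O(1/M_2)$ per anchor. Every other node of $R$ at which $y$ is high is covered.

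We next bound the load. Let $f$ be a maximum of $z$ samples. If the sample $g$ attains the maximum at $v$, then $\Delta f(v)\le\Delta g(v)$. Since $\Delta f-b$ sums to zero, $f$ has defect at most $2zB$. So the terms of $\sigma$ and $\chi$ involving only references sum to $\tilde O(zB)$. By the second property, each node lies in $W$ with probability $\tilde O(1/z)$.

Raise all references by a common constant, small enough that no pattern changes, to remove ties with $y$. Then (1) gives
$$\Phi(f,y)=\Phi(y,f)\le2\sum_{v\in W}\sigma(v).$$
By Lemma 10 the expected load is $\tilde O(B)$. It exceeds $\tilde O(M^{33})B$ with probability at most $M^{-33}$.

Repeat the construction with all signs reversed, including the roles of minima and maxima in $y^I$ and $b^I$. This handles the nodes with $\nu'(S_v(y))\ge1-\eta$.

Loose nodes have now been treated for every value of $\nu'(S_v(y))$. If $v$ deviates but is not loose, Markov's inequality shows that this value is at most $\eta$ or at least $1-\eta$. Summing the exceptional fractions and failure probabilities over the anchors finishes the proof. ∎

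#### Covering Predictable Nodes

For the remaining nodes we move the defect onto $R$ and spread it out.

**Lemma 14.** *Let $R\subseteq U$ and $\kappa>0$. Each $y$ of defect at most $B$ has an associated potential $g$ such that $s=\Delta g-b$ satisfies:*

1. *$s$ vanishes outside $R$, $\|s\|_\infty\le\kappa$ and $\|s\|_1\le3B$.*
2. *$g_v=y_v$ for all but $2B/\kappa$ nodes of $R$.*
3. *For any two such triples $(y,g,s)$, $(y',g',s')$ and any real $\xi$,*
$$\Phi(g,g'+\xi)\le Q(\xi):=\sum_{v:\ y_v-y'_v>\xi}(s_v-s'_v).$$

*Proof.* The map $\Delta$ is the gradient of a convex, piecewise quadratic function $\Psi$, and $y^0$ minimizes $\Psi(g)-b\cdot g$. Hence
$$\Psi(g)-b\cdot g+\kappa\sum_{v\in R}|g_v-y_v|$$
is bounded below. It is quadratic on finitely many polyhedra, so it attains its minimum. Let $g$ be the minimizer of least norm. Optimality gives $s=0$ outside $R$, $|s_v|\le\kappa$, and $s_v=\kappa\operatorname{sign}(y_v-g_v)$ at nodes of $R$ with $y_v\ne g_v$.

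Adding (1) for $(y,g)$ and for $(g,y)$ yields
$$\Phi(y,g)+\Phi(g,y)+\sum_{y_v\ne g_v}|s_v|\le B .$$
This proves the second claim. At a node with $y_v=g_v$, the value $|\Delta g-\Delta y|(v)$ is at most the contribution of its edges to $\Phi(y,g)+\Phi(g,y)$. Summing gives $\|s\|_1\le3B$.

If $s_v>s'_v$, then $g_v\le y_v$ and $g'_v\ge y'_v$. If $s_v<s'_v$, the reverse inequalities hold. In either case,
$$(s_v-s'_v)\,1[g_v-g'_v>\xi]\le(s_v-s'_v)\,1[y_v-y'_v>\xi].$$
Summing and using (1) proves the third claim. ∎

The next lemma shrinks the set $R$ of nodes that have not yet been dealt with.

**Lemma 15.** *Let $\nu$ be a distribution and $R\subseteq U$ with $|R|\ge M^6$. There are an event of probability at least $2^{-M_3^3}$, a set $R'\subseteq R$, and $\tilde O(M^{10})$ arrangements of types 2 and 3. On the event, these arrangements satisfy the bounds of Lemma 13, and one of the following alternatives holds throughout.*

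**(A)** *$|R'|\le(1-M^{-21}/2)|R|$, and all nodes of $R\setminus R'$ are covered.*

**(B)** *$|R'|\le|R|/M$, and every node of $R\setminus R'$ is covered or belongs to a set of **tame** nodes depending on $y$. There are also $\tilde O(1)$ arrangements of type 1, each with $\tilde O(1)$ references and load $\tilde O(B)$. Their sets $U_I$ are constant on the event, and their vectors $b^I$ vary by at most $B/N^2$ in the $1$-norm.*

*In case (B), one can forbid $\tilde O(M^6)B$ arcs so that each remaining $\theta$-path in $U$ with tame ends splits into $\tilde O(1)$ pieces. Each piece is listed, has constant light pattern of type 1, or contains no tame node.*

*Proof.* **Step 1: Nested classes.** Put $t=10\log_2N$ and $\kappa=M^2B/|R|$. Apply Lemma 12 to the variables $s_v/\kappa$, $v\in R$, from Lemma 14, with $\tau=2t(t+1)M_3^2$ and $\gamma=M^{-42}$. Draw $y\sim\nu$ and let $\Omega_1$ be its part.

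We perform $t(t+1)$ rounds. In round $i$, given $\Omega_i$:

- Draw $M^{10}$ anchors uniformly from $R$. Call the first $M^3$ of them **main**.
- Apply Lemma 13 to $\nu$ conditioned on $\Omega_i$.
- Draw an independent sample $y^i$ from this conditional distribution. Let $g^i$ be its potential from Lemma 14, and put $h^i=y-y^i$.
- Let $\Omega_{i+1}$ fix the part of $y$, and all comparisons of $h^i_{a'}-h^i_a$ with $4N\theta$, for main anchors $a,a'$ and $\theta\in\Theta\cup\{0\}$.

We regard the random choices as made in advance for every possible $\Omega_i$. The final classes split each $\Omega_1$ into at most $2^\tau$ pieces.

Let $\omega$ be the probability that a random node of $R$ is loose in some round. Suppose $\omega>M^{-21}$. The failure probabilities and exceptional fractions in Lemma 13 total $\tilde O(M^{-22})$. So with probability at least $M^{-21}/4$, no failure occurs and at least $M^{-21}|R|/2$ nodes are loose in some round and never exceptional. These nodes are determined by the final class. Fixing the random choices and a final class gives (A).

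From now on, assume $\omega\le M^{-21}$.

**Step 2: Cuts between the samples are cheap.** We claim that with probability $1-o(1)$,
$$\Phi(g^i,g^{i'}+\xi)\le M^{-7}B\qquad\text{for all }i,i'\text{ and }\xi\in\mathbb R.\tag{6}$$
For $i=i'$ the left side is zero. Let $i<i'$; the other order is symmetric. Given $\Omega_i$, the samples $y^i,y^{i'}$ are independent and identically distributed, and they are independent of the anchors of round $i$.

Consider $Q$ from Lemma 14 for this pair, at the level $\xi_a=y^i_a-y^{i'}_a$ of an anchor. Given $\Omega_i$ and the anchors,
$$\mathbb E\,Q(\xi_a)=2\sum_{v\in R}\operatorname{Cov}(s_v,q_{va}).$$
Within $\Omega_i$, we have
$$\operatorname{Cov}(s_v,q_{va})\le\mathbb E\bigl|\mathbb E[s_v\mid\text{part}]-\mathbb Es_v\bigr|+2\kappa\,\mathbb E|q_{va}-\hat q_{va}| .$$
Average over $v$, $\Omega_i$ and the random choices. The first term is at most $\kappa M^{-21}$ by the choice of the initial partition. The second is at most $2\kappa(\eta^2+\omega)$. Thus $\mathbb E\,Q(\xi_a)=O(M^{-19}B)$. Since $Q\ge0$, Markov's inequality shows that $Q(\xi_a)\le M^{-8}B$ for all anchors and pairs of rounds, with probability $1-o(1)$.

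With the same probability, the anchors cut $R$, ordered by $y^i-y^{i'}$, into runs of size $\tilde O(|R|/M^{10})$. Also $Q(-\infty)=0$. Hence each value of $Q$ is within $\tilde O(\kappa|R|/M^{10})$ of $0$ or of some $Q(\xi_a)$. This proves (6).

**Step 3: Separations occur in both directions.** For $v\in R$ and a main anchor $a$ of round $i$, define the predicted sign
$$\psi_i(v,a)=\operatorname{sign}\bigl(\hat q_{va}(y)-\hat q_{va}(y^i)\bigr).$$
Say that round $i$ **lifts** $(u,v)$ at scale $\theta\in\Theta\cup\{0\}$ if there are main anchors $a,a'$, possibly equal, with
$$\psi_i(u,a)=-1,\qquad\psi_i(v,a')=+1,\qquad h^i_{a'}-h^i_a\ge4N\theta .$$
This event is determined by $\Omega_{i+1}$ and the random choices made so far. Exchanging $y$ and $y^i$ turns it into the event that $(v,u)$ is lifted. Thus, given the past and given that one of the two events occurs, the probability that only $(u,v)$ is lifted is at most $1/2$.

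A union bound with $2^{-t}=N^{-10}$ shows that, with probability $1-o(1)$, for all $u,v,\theta$ and every interval of rounds,
$$\text{if }t\text{ of its rounds lift }(u,v)\text{ at scale }\theta\text{, then one of its rounds lifts }(v,u)\text{ at scale }\theta.\tag{7}$$

**Step 4: Choosing the event.** Let $Y(y)$ consist of the nodes $v\in R$ such that in every round:

- $v$ is not exceptional, and $g^i_v=y^i_v$;
- for each main anchor $a$, we have $|\hat q_{va}(y)-\hat q_{va}(y^i)|>2\eta$, and $v$ deviates at neither $y$ nor $y^i$.

For these nodes, $\psi_i(v,a)$ is the actual sign of $h^i_v-h^i_a$.

In one round, a fraction at most $2M^{-2}$ of $R$ has $g^i_v\ne y^i_v$, and a fraction at most $M^{-3}$ consists of main anchors. For a given anchor, a random node deviates with probability at most $\eta+\omega$. For $v\neq a$, the two quantiles are within $4\eta$ of each other with probability at most $8\eta$. Hence $|R\setminus Y(y)|\le|R|/(2M)$ with probability $1-o(1)$. With the same probability, the main anchors of each round cut the $h^i$-order on $R$ into runs of size $\tilde O(|R|/M^3)$.

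Define the **base functions**
$$G^{i,a}=g^i+h^i_a\qquad(a\text{ a main anchor of round }i).$$
Given the final class, they depend on $y$ only through $\tilde O(M^3)$ shifts. Locate each difference of two shifts among $N^{O(\log N)}$ suitable thresholds. This determines the order of the base functions at each node. It also determines all values $\varphi(c(uv)+G_u-G'_v)$ for base functions $G,G'$, up to $B/(2N^3)$.

Fix the random choices so that all the high-probability statements above, and those of Lemma 13, hold with probability at least $1/2$. Intersect this event with a most likely choice of the final class and of these locations. The result has probability at least $2^{-M_3^3}$.

Fix $y^*$ in this event and put $Y=Y(y^*)$. For another $y$ in the event, call the nodes of $Y\cap Y(y)$ **predictable**. A node in $Y\setminus Y(y)$ is nonexceptional and deviates at $y$, so it is covered.

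**Step 5: Arrangements of type 1.** Divide the rounds into $t+1$ blocks of $t$ consecutive rounds. Each block gives one arrangement.

For $u,v\in Y$, write $u\preceq v$ if $\psi_i(u,a)\le\psi_i(v,a)$ for all rounds of the block and all their main anchors. The signs are actual signs for $y^*$, so in this case no round of the block lifts $(v,u)$ at scale $0$. By (7), some round does not lift $(u,v)$ either, and in this round $u$ and $v$ lie in the same run. Hence each $u$ is comparable with at most $\rho|R|$ nodes, where $\rho=\tilde O(M^{-3})$.

Let $D_v=\{u\in Y:u\preceq v\}$. Then $\sum_u|D_u\cap D_v|\le\rho|R||D_v|$. So all but $2\rho|R|$ nodes $u$ satisfy $|D_u\cap D_v|\le|D_v|/2$.

For such a pair, a random subset of $Y$ of density about $1/(2|D_u\cup D_v|)$ meets exactly one of $D_u,D_v$ with constant probability. Using all dyadic densities, we find $j=O(\log^2N)$ nonempty sets $Y_1,\dots,Y_j$ that separate all these pairs in this sense. Define the references
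$$f^l=\min_{u\in Y_l}\ \max\{G^{i,a}:i\text{ in the block},\ \psi_i(u,a)=+1\}.$$
No maximum is empty, since no $u$ is comparable with all of $Y$.

For a predictable $v$, we have $y_v>f^l_v$ exactly when $Y_l$ meets $D_v$. This rule assigns a pattern to each $v\in Y$, independently of $y$, and each pattern is assigned to at most $2\rho|R|$ nodes.

By Step 4, the sets $U_I$ are constant on the event, and each $b^I$ varies by at most $B/N^2$. By (5), only $\tilde O(M\rho)|R|$ nodes of $Y$ have a heavy pattern in some block. Let $R'$ consist of these nodes together with $R\setminus Y$. Then $|R'|\le|R|/M$. The **tame** nodes are the predictable nodes outside $R'$.

For the collection of base functions, $\sum_v\sigma(v)=\tilde O(B)$, because shifts do not change $\Delta$. By (6), $\sum_e\chi(e)\le B$. Lemma 9 shows that each $f^l$ has defect $\tilde O(B)$. Lemma 10 then bounds the load by $\tilde O(B)$.

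**Step 6: Paths with tame ends.** Put $H^i=y-g^i$, which equals $h^i$ at tame nodes. Call the numbers $h^i_a$, for main anchors $a$, the **thresholds** of round $i$.

Between any two thresholds $\alpha<\alpha'$ of a round, choose a level $\xi$ at distance at least $(\alpha'-\alpha)/(2N)$ from all values of $H^i$. Block all these potentials $g^i+\xi$ and all base functions. This forbids $\tilde O(M^6)B$ arcs. By Lemma 1, if $\alpha'-\alpha\ge4N\theta$, no remaining $\theta$-path descends across the chosen level.

Let such a path lead from a tame node $u$ to a tame node $v$. No round lifts $(v,u)$ at scale $\theta$, as this would require a descent of the kind just excluded. By (7), fewer than $t$ rounds lift $(u,v)$. Choose a block containing none of them.

Fix a round $i$ of this block. We claim that the thresholds across which the path descends lie in three intervals of length $4N\theta$. Otherwise there are four of them, $\alpha_1<\dots<\alpha_4$, at least $4N\theta$ apart. The path visits both sides of the level chosen between $\alpha_1$ and $\alpha_2$, and can cross it only upwards. Hence $H^i_u<\alpha_2$. Likewise $H^i_v>\alpha_3$. Then round $i$ lifts $(u,v)$, a contradiction.

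Label each descent across a base function of the block by its round and interval. There are at most $3t$ labels. At the tails of two descents with the same label, $H^i$ differs by at most $(4N+1)\theta$. So the path between them is listed, with the fixed potential $g^i$.

Jump from the first to the last occurrence of each label encountered, as in Lemma 11. Between jumps there is no descent across a base function of the block. So the pattern with respect to the $f^l$ only grows there. This gives $O(tj)$ pieces, each listed or of constant pattern. If a piece of constant pattern contains a tame node, its pattern is light. ∎

**Proof of Theorem 6.** Start with $R=U$. Apply Lemma 15 repeatedly, conditioning on its event and replacing $R$ by $R'$, until $|R|<M^6$. There are $\tilde O(M^{21})$ applications. The number of kind (B) is bounded in terms of $\varepsilon$. The final event has probability at least $2^{-M_3^4}=2^{-N^{4\varepsilon}}$.

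The arrangements have the following totals.

| Type | References | Load |
|---|---|---|
| 1 | $\tilde O(1)$ | $\tilde O(1)\,B$ |
| 2 | $\tilde O(M^{31})$ | $\tilde O(M^{64})\,B$ |
| 3 | $\tilde O(M^{31})\,M_2^{20}$ | $\tilde O(M^{31})\,M_2^{60}\,B$ |

There are at most $N^2$ cells. For type 1, use the vectors $b^I$ of one fixed potential in the event; this adds at most $B$ to the total defect. Since $M_2^\varepsilon=M^{100}$ and $M_3^\varepsilon=M_2^{100}$, the first assertion follows.

Let $F$ contain the forbidden arcs from (B), and block all references of types 2 and 3. Then $|F|\le M_3B$. The list $L$ consists of the arc costs and the differences of these references and of the potentials $g^i$. It has at most $N^4$ members.

Now split a $\theta$-path in $U$ that avoids $F$. Listed pieces are set aside whenever they arise.

1. Process the applications of kind (B) in turn. In each unfinished piece, split the part between its first and last tame nodes by Lemma 15, and set aside the pieces of light pattern. Also split off the two arcs adjacent to this part. In total this produces $\tilde O(1)$ pieces, and no unfinished piece contains a tame node.
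2. Remove the fewer than $M^6$ nodes of the final set $R$ by splitting off their incident arcs.
3. Apply Lemma 11 with all references of type 2. Of the resulting $\tilde O(M^{68})$ pieces, set aside those of constant pattern that contain a node covered by an arrangement of type 2.
4. Apply Lemma 11 with all references of type 3. This gives at most $M_2^{42}$ pieces. Every node on them is covered by an arrangement of type 3.

Each unlisted piece now has a constant light pattern $I$ in some arrangement. It lies in $U_I$, and it is a $\theta$-path of $y^I$ because $y^I=y$ on its nodes. The counts satisfy the second assertion. ∎

## 5. Concluding Remarks

A linear motion of the sites, or any family of costs depending linearly on a fixed number of parameters, passes through only $2^{(nk)^{o(1)}}$ uniquely optimal clusterings. Replacing an arc by parallel arcs extends Theorem 2 to polynomially bounded integer capacities. The exponential examples for parametric flows therefore need their large capacities.

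The result is asymptotic, and it does not reach the lower bound $n^{\Omega(\log n)}$. Whether the shadows of the Birkhoff polytope are quasi-polynomial remains open. The proof relies on pointwise minima and maxima of node potentials, so it also leaves open the corresponding question for matchings in non-bipartite graphs.
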